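\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}{\bar{\jmath}}

\begin{document}

\title{Deterministic $k$-server against weak adversaries\\ via lazy trees and entropic networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in every metric space, the motion of $h$ fractional servers can be rounded online and deterministically to the motion of $(1+\e)h$ actual servers, at a loss of $\mathrm{poly}(\e^{-1}\log h)$ in the movement cost. Together with the recent $O((\log h)^2)$-competitive randomized $h$-server algorithm, this gives a deterministic algorithm with $(1+\e)h$ servers that is $O(\e^{-4}(\log h)^{10})$-competitive against $h$ offline servers. For general metric spaces, no deterministic $o(h)$ bound was known with any number of online servers. The rounding replaces random tree embeddings by an electrical network that comes from multiscale entropic regularization.
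\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $(X,d)$ be a metric space, possibly infinite, and fix integers $k>h\geq2$. For finitely supported signed measures $\mu,\nu$ of equal total mass, let $\W(\mu,\nu)$ be the least cost of transporting $(\mu-\nu)_+$ to $(\mu-\nu)_-$. A \emph{configuration} is a multiset of points, which we view as a measure.

In the \emph{$(h,k)$-server problem}, requests $\mathbf r=\langle r_t\in X:t\geq1\rangle$ arrive one at a time. An online algorithm answers $r_t$ with a configuration $S_t$ of $k$ servers that contains $r_t$, and it pays $\sum_t\W(S_{t-1},S_t)$. Write $\cost_h^*(\mathbf r)$ for the least cost of serving $\mathbf r$ offline with only $h$ servers. The algorithm is \emph{$c$-competitive} if its cost is at most $c\cdot\cost^*_h(\mathbf r)+\beta$ for all $\mathbf r$, where $\beta$ does not depend on $\mathbf r$. Extra servers can be left idle, so we set
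\[
\e:=\min\{1,(k-h)/h\}
\]
and assume from now on that $k=(1+\e)h$.

\paragraph{Fractional servers.}
A \emph{fractional trajectory} is a sequence $z=\langle z_t:t\geq0\rangle$ of finitely supported nonnegative measures of a common mass. Its movement is $\|z\|:=\sum_{t\geq1}\W(z_{t-1},z_t)$.

The mirror descent algorithms for metrical task systems \cite{BCLL21} and for $k$-server \cite{BCLLM18} compute fractional trajectories deterministically, on trees. They reach general metrics through random tree embeddings \cite{Bar96,FRT04}, and they reach actual servers through random rounding. When $k=h$, the randomness cannot be removed, as the deterministic ratio is at least $h$ \cite{MMS90}. We show that a small fraction of extra servers replaces both uses of randomness.

\paragraph{Contributions and related work.}
On uniform metrics, the deterministic ratio is exactly $k/(k-h+1)$ \cite{ST85}, and the same holds on weighted stars \cite{You94}. It has long been asked whether extra servers give a comparable benefit on every metric space.

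Koutsoupias \cite{Kou99} proved that the work function algorithm is $2h$-competitive. The recent proof of the $k$-server conjecture \cite{CKZ26} gives ratio $h$ without using the extra servers at all. Bansal, Eli\'a\v s, Je\.z and Koumoutsos \cite{BEJK19} obtained constant ratios on trees of bounded depth. They also showed that double coverage and the work function algorithm have ratio $\Omega(h)$ no matter how large $k$ is. In the other direction, there is a lower bound of $\Omega(\log\log h)$ for every $k$ \cite{BBCJ20}. To our knowledge, no deterministic $o(h)$ upper bound was known for general metrics, even as $k\to\infty$.

\begin{theorem}\label{thm:main}
On every metric space, the $(h,k)$-server problem has a deterministic algorithm with competitive ratio $O(\e^{-4}(\log h)^{10})$.
\end{theorem}

The lower bounds above show that a dependence on $h$ and a polynomial dependence on $1/\e$ are both necessary. Theorem~\ref{thm:main} follows from a rounding theorem that makes no reference to requests.

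\begin{theorem}\label{thm:round}
Let $z$ be a fractional trajectory of mass $h$, revealed online, with $z_0=h\delta_o$ for some $o\in X$. There is a deterministic online rule that produces configurations $S_t$ of $k$ servers, with $S_0=k\delta_o$, such that
\[
S_t(a)\geq\lfloor z_t(a)\rfloor\quad\text{for all $t$ and all $a\in X$},
\qquad\text{and}\qquad
\|S\|\leq O\big(\e^{-4}(\log h)^8\big)\,\|z\|\,.
\]
\end{theorem}

Thus any $c$-competitive randomized $h$-server algorithm yields a deterministic $(h,k)$-server algorithm on the same space, with ratio $O(c\,\e^{-4}(\log h)^8)$. Theorem~\ref{thm:main} takes $c=O((\log h)^2)$ from the preprint \cite{Ope26}; this value of $c$ is optimal \cite{BCR23}. The proof of Theorem~\ref{thm:round} is self-contained. Applied to \cite{BCLLM18} instead, it gives ratio $O(\e^{-4}(\log h)^{10}\log n)$ on $n$-point spaces. We have not optimized the exponents, and we make no claim about running time.

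\paragraph{Rounding without a random tree.}
On a fixed tree, one can round edge by edge: a server crosses an edge once enough fractional mass has crossed it. In a general metric, a unit of mass may gather at a point from many distant places, each contributing very little. Whichever place supplies the server is then left with a debt to all the others, and repeated debts can grow longer and longer.

We record the rounding error as an electrical flow, and we move a server when doing so releases enough energy. The flow lives on three structures.
\begin{enumerate}
\item A \emph{fine tree} spans every point that holds a unit of mass. Each of its edges carries a current of at most $\frac12+O(\e)$, which is why $(1+\e)h$ servers suffice.
\item A \emph{coarse tree} is built in the same way, with a unit of mass $\mathrm{poly}(\e^{-1}\log h)$. It holds a reserve of servers.
\item An \emph{entropic network} on the coarse tree makes the effective resistance between any two of its vertices at most a constant times their distance. It takes the place of the random embedding. Its weighted degrees are polylogarithmic, so the reserve absorbs the errors it creates.
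\end{enumerate}

Several ingredients have antecedents. The trees are rent-or-buy networks in the sense of \cite{KM00}. Minimizing a potential plus the distance to the previous state is used in \cite{CM24} to reduce the randomness in task systems; see \cite{CC26} for related results on servers. Electrical networks entered the $k$-server problem in \cite{CDRS93}, and our degree correction plays the role of the pairwise term in the double coverage potential \cite{CL91}. The network is obtained by Sinkhorn scaling \cite{Sin64} at every distance scale. It is controlled by a telescoping of logarithmic masses, as in the analyses of multiscale entropies on trees that began with \cite{BCLLM18,BCLL21}. A different entropic regularizer for general metrics appears in \cite{EL22}.

\section{Fractional servers and particles}

We write $a\lesssim b$ if $a\leq Cb$ for a universal constant $C$. Balls $B(a,\rho)$ are closed. A tree $T$ always has a finite vertex set $V\subseteq X$, and its edge $uv$ has length $d(u,v)$. We write $\len$ for the total length of a set of edges, and $B_T(a,\rho)$ for balls in the path metric of $T$. Note that $B_T(a,\rho)\subseteq B(a,\rho)$.

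Given conductances $g_e$, the \emph{energy} of a flow $\varphi$ is $\sum_e\varphi_e^2/g_e$. A tree edge of length $\ell$ has conductance $1/\ell$.

\subsection{Randomized algorithms}

\begin{theorem}[\cite{Ope26}]\label{thm:rand}
For every metric space and every initial configuration of $h$ servers, there is a randomized online $h$-server algorithm whose expected cost on each fixed finite sequence $\mathbf r$ is at most $O((\log h)^2)\cdot\cost_h^*(\mathbf r)+\beta$, with $\beta$ independent of $\mathbf r$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:round}]
Simulate the algorithm of Theorem~\ref{thm:rand} lazily, moving a server only when its simulated copy serves a request. This does not increase the cost, and it keeps the servers on initial points and past requests.

Let $z_t(a)$ be the expected number of servers at $a$. Then $z_t$ is a deterministic function of $r_1,\ldots,r_t$. It satisfies $z_t(r_t)\geq1$, and $\|z\|$ is at most the expected cost. At an additive cost independent of $\mathbf r$, we may start $z$ and the $k$ online servers at a single point $o$. Now apply Theorem~\ref{thm:round}.
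\end{proof}

\subsection{Particle systems}

A \emph{particle system} of mass $H$ consists of an interval $\Omega$ of length $H$ and step functions $p_t:\Omega\to X$, with $p_0\equiv o$. Its movement is
\[
\|p\|:=\sum_{t\geq1}\int_\Omega d\big(p_{t-1}(\alpha),p_t(\alpha)\big)\,d\alpha\,.
\]
By following optimal couplings, any trajectory $z$ with $z_0=H\delta_o$ can be realized online by a particle system for which $p_t$ has distribution $z_t$ and $\|p\|=\|z\|$.

Particles with the same history form a \emph{class}. At any time there are finitely many classes. We ignore null sets, and we drop the index $t$ when the time is fixed.

\section{Two structures that follow the mass}

\subsection{Lazy trees}

\begin{lemma}\label{lem:tree}
Fix $L\geq1$, $\lambda\in[1,4]$ and $\kappa\in[\frac12,\frac35]$, and put $\Lambda:=200L$. Given a particle system $p$ of mass $H\geq2$, one can maintain online a tree $T_t$ with vertex set $V_t$ and a map $\pi_t:\Omega\to V_t$, starting from $V_0=\{o\}$, with the following properties. Let $z$ and $y$ be the distributions of $p$ and $\pi$, and define
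\[
x(v):=\lambda y(v)+\kappa(\deg v-2),\qquad v\in V\,.
\]
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $x\geq y/10$. In particular, $x$ is a nonnegative measure, and its mass is $\lambda H-2\kappa$.
\item If $a\in X$ and $z(B(a,\rho))\geq1$, then $\pi$ maps every particle in $B(a,\rho)$ into $B(a,100\rho)$.
\item If $a\in V$, then $B_T(a,\Lambda\rho)$ contains $V\cap B(a,\rho)$ or has $x$-mass at least $L$.
\item $\sum_t\big[\int d(\pi_{t-1},\pi_t)+\len(T_{t-1}\triangle T_t)+\W(x_{t-1},x_t)\big]\lesssim L\|p\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{state} is a pair $(T,\pi)$ whose vertices are among the points that $p$ has occupied so far. Regard $\deg_T-2$ as a signed measure on $V$ of mass $-2$. Define the cost of a state, and the distance between two states, by
\begin{align*}
E_t&:=\tfrac34\len(T)+\int d(p_t,\pi)\,,\\
\Delta&:=\int d(\pi,\pi')+\len(T\triangle T')+\W(\deg_T-2,\,\deg_{T'}-2)\,.
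\end{align*}
Let $A:=400L$. At time $t$, choose the state that minimizes $AE_t$ plus the distance to the previous state. There are finitely many trees, and for each of them $\pi$ can be optimized class by class.

Comparing with the choice of keeping the previous state and summing over $t$, we find that the total distance traveled is at most $A\|p\|$. This gives (T4). By the triangle inequality for $\Delta$, the current state also has the following property:
\begin{equation}\label{eq:localopt}
\text{a modification of size $\Delta$ lowers $E_t$ by at most $\Delta/A$.}
\end{equation}

(T1) Suppose a leaf $v$ has $y(v)<2/3$, and let $\ell$ be the length of its edge. Delete $v$ and reassign its particles to its neighbor. This lowers the cost by at least $\ell/12$ and has $\Delta\leq3\ell$, contradicting \eqref{eq:localopt}. So at a leaf, $x\geq y-\frac35\geq y/10$. If $T$ is a single vertex, then $x\geq H-\frac65\geq H/10$. In all other cases $x\geq y$.

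(T2) Applying \eqref{eq:localopt} to the reassignment of a class to its nearest vertex gives
\begin{equation}\label{eq:near}
d(p(\alpha),\pi(\alpha))\leq\tfrac{A+1}{A-1}\,d(p(\alpha),V)\leq2\,d(p(\alpha),V)\,.
\end{equation}
Let $a'$ be an occupied point of $B(a,\rho)$, and suppose $d(a',V)>40\rho$. Attach $a'$ to its nearest vertex, and reassign to $a'$ one unit of the particles in $B(a,\rho)$. Let $\ell\geq d(a',V)$ be the average distance from $a'$ to the former vertices of these particles. The cost drops by at least $\ell-4\rho-\frac34\ell\geq\ell/10$, while $\Delta\leq3\ell$. This contradicts \eqref{eq:localopt}. Hence $d(a',V)\leq40\rho$, and (T2) follows from \eqref{eq:near}.

(T3) Let $U:=B_T(a,\Lambda\rho)$. Suppose that $x(U)<L$ and that some vertex $b\in B(a,\rho)$ lies outside $U$. Then $y(U)<10L$, and $U$ has fewer than $2L$ vertices of degree at least three.

Follow the tree path from $a$ toward $b$, up to its first vertex outside $U$. Cut this path at its vertices of degree at least three. Then cut it greedily at fewer than $40L$ further vertices, so that the interior of each piece has $y$-mass at most $1/4$. There are at most $43L$ pieces, so one of them has length $\ell>\Lambda\rho/(43L)>4\rho$. Call its endpoints $u,u'$, with $u$ nearer to $a$.

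Delete the edges and interior vertices of this piece, reassign the particles of those vertices to $u$, and add the edge $ab$. The result is a tree, and the cost has dropped by at least $\frac34(\ell-\rho)-\frac14\ell\geq\ell/4$. The measure $\deg-2$ loses one unit at each of $u,u'$ and gains one unit at each of $a,b$. Therefore
\[
\Delta\leq\tfrac14\ell+(\ell+\rho)+\Lambda\rho+(\ell+\Lambda\rho+\rho)\leq89L\ell\,,
\]
which again contradicts \eqref{eq:localopt}.
\end{proof}

We will often use (T3) in the form
\begin{equation}\label{eq:ballmass}
x\big(B_T(a,\Lambda\rho)\big)\geq\min\big\{L,\ x(B(a,\rho))\big\}\,.
\end{equation}

\subsection{The multiscale entropic network}

Put $q:=\lceil10\ln k\rceil$ and $D:=Cq\log q$, where $C$ is a large universal constant. For conductances $g$ on $X$, write
\[
Q(f):=\tfrac12\sum_{\{u,v\}}g(u,v)\,(f(u)-f(v))^2\,.
\]

\begin{lemma}\label{lem:net}
There is a universal constant $C_0\geq1$ with the following property. Let $p$ be a particle system of mass $H\in[C_0,k]$, with distributions $\mu_t$. One can maintain online symmetric conductances $g_t$ on the support of $\mu_t$, and \emph{heights} $\varrho_t:\Omega\to\mathbb R_+$ that are constant on classes, such that:
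\begin{enumerate}[label=\textup{(N\arabic*)}]
\item $\sum_vg(u,v)\,d(u,v)\leq D\mu(u)$ for every $u$.
\item If $\mu(U),\mu(U')\geq m\geq C_0$ and $U\cup U'$ has diameter at most $\rho$, then there is a flow from $\mu|_U/\mu(U)$ to $\mu|_{U'}/\mu(U')$ with energy $\lesssim q\rho/m$.
\item $\mu\big(B(p(\alpha),4\varrho(\alpha))\big)\geq1$. Moreover, $\varrho(\alpha)\leq2q\rho$ whenever $\mu(B(p(\alpha),\rho))\geq C_0$.
\item $\sum_t\big[\sup_f|Q_t(f)-Q_{t-1}(f)|+\int|\varrho_t-\varrho_{t-1}|\big]\lesssim qD\|p\|$, where $f$ ranges over the $1$-Lipschitz functions on $X$.
\end{enumerate}
\end{lemma}

Consider a pseudometric $d$ on $\Omega$ that depends only on the classes of its arguments. Let $m_\alpha(\rho)$ be the mass of the particles within distance $\rho$ of $\alpha$. For each scale $s\in\{2^i:i\in\mathbb Z\}$, take weights $u_s:\Omega\to(0,1]$ and define
\begin{gather*}
w_s(\alpha,\gamma):=e^{-q\,(d(\alpha,\gamma)/s-1)_+},\qquad
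Z_s(\alpha):=1+\int w_s(\alpha,\gamma)\,u_s(\gamma)\,d\gamma,\\
P_s(\alpha,\gamma):=w_s(\alpha,\gamma)\,u_s(\alpha)\,u_s(\gamma)\,.
\end{gather*}
Call $u_s$ \emph{balanced} if $\frac12\leq u_sZ_s\leq2$ everywhere. In that case $\int P_s(\alpha,\gamma)\,d\gamma\leq2$.

\begin{lemma}\label{lem:balanced}
Suppose that every $u_s$ is balanced.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $d(\alpha,\alpha')\leq s/q$, then $P_s(\alpha,\cdot)\leq4e^2P_s(\alpha',\cdot)$.
\item $P_s(\alpha,\gamma)\lesssim1/(1+m_\alpha(s/q))$ for all $\gamma$. In particular, $u_s(\alpha)^2\lesssim1/(1+m_\alpha(s/q))$.
\item For every $\alpha$,
\[
\sum_s\int P_s(\alpha,\gamma)\max\Big\{\frac{d(\alpha,\gamma)}s,\frac{d(\alpha,\gamma)^2}{s^2}\Big\}\,d\gamma\leq D\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $d(\alpha,\alpha')\leq s/q$, then $w_s(\alpha,\cdot)$ and $w_s(\alpha',\cdot)$ agree within a factor $e$. So do $Z_s(\alpha)$ and $Z_s(\alpha')$, and therefore $u_s(\alpha)$ and $u_s(\alpha')$ agree within a factor $4e$. This gives (a).

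The same comparisons give
\[
Z_s(\gamma)\geq1+m_\alpha(s/q)\,w_s(\alpha,\gamma)\,u_s(\alpha)/(4e^2)\,.
\]
Now (b) follows from $u_s(\gamma)\leq2/Z_s(\gamma)$ and $w_s(\alpha,\gamma)u_s(\alpha)\leq1$.

For (c), abbreviate $d=d(\alpha,\gamma)$ and $m=m_\alpha$, and split into three ranges.

\emph{Range $d\leq s/q$.} By (b), $P_s\lesssim1/(1+m(d))$. The ratios $d/s$ sum to at most one. So this range contributes $\lesssim\int d\gamma/(1+m(d))\leq\ln(1+H)$.

\emph{Range $s/q<d\leq2s$.} Scale $s$ contributes at most a constant times
\[
\min\Big\{1,\ \frac{m(2s)-m(s/q)}{1+m(s/q)}\Big\}\lesssim\ln\frac{1+m(2s)}{1+m(s/q)}\,.
\]
The sum over $s$ telescopes to $O(\log q\cdot\ln(1+H))$.

\emph{Range $d>2s$.} For each $\gamma$, the terms $e^{-q(d/s-1)}(d/s)^2$ sum to $O(e^{-q})$. Since $He^{-q}\leq1$, this range contributes $O(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
\emph{Maintaining balanced weights.} Between times $t-1$ and $t$, we interpolate the distances between particles linearly, with a parameter $\tau\in[0,1]$. This is a path of pseudometrics. If $\delta(\alpha):=d(p_{t-1}(\alpha),p_t(\alpha))$, then $|\partial_\tau d(\alpha,\gamma)|\leq\delta(\alpha)+\delta(\gamma)$.

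The scales are handled separately. Consider the dual objective of an entropy-regularized transport problem,
\[
\Psi_s(u):=\frac12\iint w_s(\alpha,\gamma)\,u(\alpha)\,u(\gamma)\,d\alpha\,d\gamma+\int(u-\ln u)\,.
\]
It is strictly convex and coercive in $\ln u$. Its minimizer $u_s^*$ satisfies $uZ=1$, and so it is balanced. We start with $u_s=u_s^*$.

Whenever $u_sZ_s\geq2$ on a class $E$, multiply $u_s$ on $E$ by $\theta=3/4$. Whenever $u_sZ_s\leq1/2$ on a class $E$, multiply $u_s$ on $E$ by $\theta=4/3$. Both updates preserve $u_s\leq1$. With $I:=\int_Eu_sZ_s$, an update changes $\Psi_s$ by at most
\[
(\theta-1)I+\tfrac12(\theta-1)^2I-|E|\ln\theta\leq-\tfrac1{25}(I+|E|)\,.
\]
Since $\Psi_s$ is bounded below and increases at a bounded rate between updates, each time step has finitely many updates at scale $s$. Between updates, $u_s$ is balanced.

Between updates we have
\[
|\partial_\tau\Psi_s(u_s)|\leq\frac qs\int\delta(\alpha)\int_{d(\alpha,\gamma)\geq s}P_s(\alpha,\gamma)\,d\gamma\,d\alpha\,.
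\]
By the envelope theorem, the same bound holds for $\min\Psi_s$, with $u_s^*$ in place of $u_s$. The gap $\Psi_s(u_s)-\min\Psi_s$ is nonnegative and is initially zero. Multiply by $s$, sum over the scales, and apply Lemma~\ref{lem:balanced}(c) to both families of weights. This gives
\begin{equation}\label{eq:updates}
\sum_{\text{updates}}s\,(I+|E|)\lesssim qD\|p\|\,.
\end{equation}

\emph{Conductances and heights.} For points $v\neq v'$, define
\[
g(v,v'):=\sum_s\frac1s\iint_{p(\alpha)=v,\ p(\gamma)=v'}P_s(\alpha,\gamma)\,d\alpha\,d\gamma\,,
\qquad
\varrho(\alpha):=\sum_{s\,:\,u_s(\alpha)\geq1/8}s\,.
\]
Using Lemma~\ref{lem:balanced}(b), choose $C_0$ so that $m_\alpha(s/q)\geq C_0$ implies $u_s(\alpha)<1/8$.

Property (N1) is immediate from Lemma~\ref{lem:balanced}(c).

For (N2), we may assume $\rho>0$. Take $s\in[q\rho,2q\rho)$ and a particle $\alpha_0$ in $U$, and let $\nu:=P_s(\alpha_0,\cdot)$. Then $|\nu|:=\int\nu\geq\frac12-\frac18$. Send flow from each particle $\alpha$ in $U$ to each particle $\gamma$, with density $\nu(\gamma)/(|\nu|\,\mu(U))$. By Lemma~\ref{lem:balanced}(a), its energy with respect to the conductances $P_s/s$ is $\lesssim s/\mu(U)$. Merging parallel edges does not increase the energy. Subtracting the corresponding flow out of $U'$ proves (N2).

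The upper bound in (N3) holds because $u_s(\alpha)<1/8$ for all $s\geq q\rho$. For the lower bound, every scale $s>\varrho(\alpha)$ has $u_s(\alpha)<1/8$, and hence $Z_s(\alpha)\geq4$. This forces $m_\alpha(2s)\geq3-He^{-q}\geq1$. Take $s\leq2\varrho(\alpha)$, or let $s\to0$ if $\varrho(\alpha)=0$.

It remains to prove (N4). An update changes $\int\varrho$ by at most $s|E|$, so the heights are covered by \eqref{eq:updates}. Given a $1$-Lipschitz function $f$, let
\[
f_\tau(\alpha):=(1-\tau)f(p_{t-1}(\alpha))+\tau f(p_t(\alpha))\,.
\]
This function is $1$-Lipschitz for the interpolated distances. The quantity
\[
\sum_s\frac1{4s}\iint P_s(\alpha,\gamma)\,(f_\tau(\alpha)-f_\tau(\gamma))^2\,d\alpha\,d\gamma
\]
passes from $Q_{t-1}(f)$ to $Q_t(f)$.

An update changes it by $\lesssim s(I+|E|)$. Here the pairs with $d\leq2s$ give the first term, and the others give the second, because $u_s\leq1$ and $He^{-q}\leq1$. Between updates, the derivative of the term of scale $s$ is at most a constant times
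\[
\iint P_s(\alpha,\gamma)\Big(q\,\frac{d(\alpha,\gamma)^2}{s^2}+\frac{d(\alpha,\gamma)}s\Big)\,\delta(\alpha)\,d\gamma\,d\alpha\,.
\]
By Lemma~\ref{lem:balanced}(c), these bounds sum to $O(qD\int\delta)$. Together with \eqref{eq:updates}, this proves (N4).
\end{proof}

\section{Rounding by an electrical potential}

We now prove Theorem~\ref{thm:round}. Choose large universal constants $C_1,C_2,C_3$, in this order, and set
\begin{gather*}
R:=C_1qD,\qquad M:=4R/\e,\qquad L:=20C_0M,\qquad\Lambda:=200L,\\
\zeta:=\eta:=\e/160,\qquad\kappa:=\tfrac12+\e/20,\qquad\jb:=\tfrac12+\eta,\\
K_1:=10^6,\qquad K_2:=C_2\Lambda,\qquad K_0:=C_3\,q\Lambda K_2,\qquad\omega:=1/(4K_1D)\,.
\end{gather*}

\subsection{The two layers}

If $k<L$, put $H_0:=k$. In this case only the fine layer is used, and everything concerning the coarse layer should be omitted. Otherwise, put $H_0:=(k+R)/(1+\e/4)$. In both cases $(1+\e/2)h\leq H_0\leq k$.

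\paragraph{The fine layer.}
Realize $z$ by a particle system, and apply Lemma~\ref{lem:tree} with the parameters $L$, $\kappa$ and $\lambda:=(H_0+2\kappa)/h\in[1+\e/2,\,4]$. This gives a tree $T^0$ on a set $V^0$, and a measure $x^0$ of mass $H_0$.

\paragraph{The coarse layer.}
Realize $x^0$ by a particle system $p$ on an interval $\Omega$. From now on, ``particle'' refers to this system. Apply Lemma~\ref{lem:tree} to $p$ with all masses divided by $M$, and with parameters $(L,\lambda,\kappa)=(1,1,\frac12)$. This gives a tree $T^1$ on a set $V^1$, and a map $\pi:\Omega\to V^1$. Let $x^1$ be $R$ times the measure that the lemma provides. Its mass is $R(H_0/M-1)=k-H_0$.

Apply Lemma~\ref{lem:net} twice. The first application is to a particle system realizing $x^1$. It gives conductances $g$, and we call the graph on $V^1$ with conductances $\omega g$ the \emph{network}. The second application is to $p$ with all masses divided by $10M$, and it gives heights $\varrho$. In the original units, (T1), (T2) and (N3) imply the following.
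\begin{enumerate}[label=(F\arabic*)]
\item $|\pi^{-1}(v)|\leq10M\,x^1(v)/R$ for every $v\in V^1$.
\item If $x^0(B(a,\rho))\geq M$, then $\pi$ maps every particle in $B(a,\rho)$ into $B(a,100\rho)$.
\item $x^0(B(p(\alpha),4\varrho(\alpha)))\geq10M$, and $\varrho(\alpha)\leq2q\rho$ whenever $x^0(B(p(\alpha),\rho))\geq L$.
\end{enumerate}

\begin{lemma}\label{lem:resist}
Between any $u,v\in V^1$ there is a unit flow, on $T^1$ and the network, with energy at most $1000\,d(u,v)$.
\end{lemma}

\begin{proof}
Let $\ell:=d(u,v)$. If the tree path from $u$ to $v$ has length at most $200\ell$, use it. Otherwise, by (T3), the tree balls of radius $200\ell$ around $u$ and $v$ each have $x^1$-mass at least $R$.

Spread the flow from $u$ over its ball in proportion to $x^1$, and collect it at $v$ in the same way. Each of these two flows is an average of paths of length at most $200\ell$, so their sum has energy at most $800\ell$. Join the two balls by the flow from (N2). Its energy is $\lesssim q\ell/(\omega R)$, which is at most $\ell$ when $C_1$ is large.
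\end{proof}

\subsection{The algorithm}

Servers are placed on the disjoint union $V^0\sqcup V^1$. Distances, and the cost of moving, ignore the layer. Write $x:=x^0+x^1$, a measure of mass $k$.

Given a configuration $S$, consider flows that bring a net amount $x(v)-S(v)$ into each vertex $v$. They may use four kinds of edges.
\begin{itemize}
\item \emph{Tree edges} of $T^0$ and $T^1$. A current $j$ on an edge of length $\ell$ costs $\ell j^2/2$.
\item \emph{Network edges}. A current $j$ between $u$ and $v$ costs $j^2/(2\omega g(u,v))$.
\item \emph{Links}. Each particle $\alpha$ joins $p(\alpha)\in V^0$ to $\pi(\alpha)\in V^1$. It may carry a flow of density $j(\alpha)\in[-\zeta,\zeta]$, and the links cost $K_2\int\varrho\,|j|$ in total. Links are grouped by class, so there are finitely many.
\item \emph{Shipments}. Any amount $j\geq0$ may be sent from a vertex $u$ to another vertex $v$ of the same layer $i$, at cost $K_i\,d(u,v)\,j$.
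\end{itemize}
Let $\Phi(S)\in[0,\infty]$ be the least cost of such a flow. Whether $\Phi(S)$ is finite depends only on the number of servers in each layer.

At time $0$, all servers are at $o$, and $\lfloor H_0\rfloor$ of them are in the fine layer. All heights vanish and $\zeta H_0\geq1$ if there is a coarse layer, so $\Phi=0$. At time $t\geq1$, the algorithm does the following.
\begin{enumerate}
\item Update both layers, the network and the heights.
\item Move each server to the nearest vertex of its layer. Call the result $\tilde S_t$.
\item Choose $S_t$ and a flow $j$ for it so as to minimize $\cost(j)+\eta\,\W(\tilde S_t,S_t)$. Among the minimizers, choose one with the least total link flow $\int|j(\alpha)|\,d\alpha$.
\end{enumerate}

\subsection{The equilibrium}

Fix a time $t\geq1$, and write $(S,j)$ for the chosen pair. By the triangle inequality, every other pair $(S',j')$ satisfies
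\begin{equation}\label{eq:equil}
\cost(j')+\eta\,\W(S,S')\geq\cost(j)\,,
\end{equation}
and the inequality is strict if $j'$ has less total link flow than $j$.

The flow problem is convex, with piecewise linear or quadratic costs, so it has Lagrange multipliers $f:V^0\sqcup V^1\to\mathbb R$. They have the following properties.
\begin{itemize}
\item On a tree edge or a network edge, the current from $u$ to $v$ is the conductance times $f(v)-f(u)$.
\item On layer $i$, the function $f$ is $K_i$-Lipschitz. A shipment from $u$ to $v$ implies $f(v)-f(u)=K_i\,d(u,v)$.
\item If the values of $f$ at the ends of a link differ by more than $K_2\varrho(\alpha)$, then the link is saturated toward the larger value.
\end{itemize}

Suppose that $b$ holds a server, and let $\varphi$ be a unit flow from $a$ to $b$ on tree and network edges, with energy $\mathcal E$. After the server moves from $b$ to $a$, the flow $j+\varphi$ is feasible, and it costs $\cost(j)+f(b)-f(a)+\mathcal E/2$. Hence
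\begin{equation}\label{eq:move}
f(a)-f(b)\leq\mathcal E/2+\eta\,d(a,b)\,.
\end{equation}

Put $\xi_0:=\zeta$, $\xi_1:=\frac12$, $\kappa_0:=\kappa$ and $\kappa_1:=R/2$. At a vertex $v$ of layer $i$, we have
\begin{equation}\label{eq:leak}
\text{the flow through links and network edges is at most $\xi_i\,x(v)$ in absolute value.}
\end{equation}
This is clear in the fine layer. In the coarse layer, the links carry at most $10\zeta Mx(v)/R=x(v)/4$ by (F1), and the network carries at most $\omega K_1Dx(v)=x(v)/4$ by (N1).

We also have $x(v)\geq\kappa_i(\deg v-2)$. The margins $\sigma_i:=1-\xi_i-\jb/\kappa_i$ satisfy $\sigma_0\geq\e/20$ and $\sigma_1\geq1/4$.

\begin{lemma}\label{lem:currents}
Fix a layer $i$ and a level $\theta\in(-\infty,\infty]$. Suppose that no vertex of this layer with $f<\theta$ receives a shipment.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The current leaving a vertex with $f<\theta$ along any tree edge is at most $\jb$. Consequently, $\min\{f,\theta\}$ is $1$-Lipschitz for the path metric of $T^i$.
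\item Let $U$ be a subtree on which $f<\theta$. If $i=0$ and $x(U)\geq M$, or if $i=1$ and $x(U)\geq R$, then $U$ holds a server.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, take a violating edge from $v$ to $v'$ with $f(v)$ minimal. If $v$ holds a server, then \eqref{eq:move}, applied to this one edge, bounds the current by $\frac12+\eta=\jb$.

So suppose that $v$ holds no server. Currents flow toward larger values of $f$, so by minimality each current entering $v$ is at most $\jb$. By \eqref{eq:leak}, the current to $v'$ is then at most
\[
\jb\,(\deg v-1)-(1-\xi_i)\,x(v)\leq\jb\,.
\]
Here we used $(1-\xi_i)x(v)\geq\jb\,x(v)/\kappa_i\geq\jb\,(\deg v-2)$. This is a contradiction.

For (b), the number of tree edges leaving $U$ is $2+\sum_{v\in U}(\deg v-2)\leq2+x(U)/\kappa_i$. By (a), each of them brings in at most $\jb$. If $U$ holds no server, then
\[
(1-\xi_i)\,x(U)\leq\jb\,\big(2+x(U)/\kappa_i\big)\,.
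\]
Thus $x(U)\leq2/\sigma_i$. This is less than $M$ when $i=0$, and less than $R$ when $i=1$.
\end{proof}

The next two lemmas show that the chosen flow makes no shipments. Their only role is to make $\Phi$ Lipschitz in the input.

\begin{lemma}\label{lem:coarse}
There are no shipments in the coarse layer.
\end{lemma}

\begin{proof}
Suppose otherwise, and take a shipment from $b$ to $a$ with $\theta:=f(a)$ minimal. Let $\ell:=d(a,b)$, so that $f(b)=\theta-K_1\ell$.

By Lemma~\ref{lem:currents}(a), we have $f\leq f(b)+200\ell<\theta$ on $U:=B_{T^1}(b,200\ell)$. Hence $a\notin U$, and (T3) gives $x(U)\geq R$. By Lemma~\ref{lem:currents}(b), some $b'\in U$ holds a server. Now $d(a,b')\leq201\ell$, so \eqref{eq:move} and Lemma~\ref{lem:resist} yield
\[
(K_1-200)\,\ell\leq f(a)-f(b')\leq501\cdot201\,\ell\,.
\]
This is false.
\end{proof}

Lemma~\ref{lem:currents} therefore applies to the coarse layer with $\theta=\infty$. Together with \eqref{eq:ballmass}, it shows that for $v\in V^1$,
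\begin{equation}\label{eq:reserve}
x^1(B(v,\rho))\geq R\quad\Longrightarrow\quad\text{there is a coarse server within distance $200\rho$ of $v$.}
\end{equation}

\begin{lemma}\label{lem:fine}
There are no shipments in the fine layer.
\end{lemma}

\begin{proof}
Again take a shipment from $b$ to $a$ with $\theta:=f(a)$ minimal, and let $\ell:=d(a,b)$. Then $f(b)=\theta-K_0\ell$. By Lemma~\ref{lem:currents}(a), the tree distance from $a$ to $b$ exceeds $\Lambda\ell$. So by (T3), the tree balls of radius $\Lambda\ell$ around $a$ and $b$ each have $x^0$-mass at least $L$. In particular, $k\geq L$ and the coarse layer is present. We will find a group of saturated links and replace one unit of their flow by the move of a server.

\emph{Saturated links.} Consider the particles within tree distance $2\Lambda\ell$ of $a$ or $b$. By (F3), their heights are at most $8q\Lambda\ell$. By (F2), $\pi$ maps them into $B(a,400\Lambda\ell)$. On these coarse vertices, $f$ is within $O(\Lambda\ell)$ of a single number $F$. At least one of the following holds:
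\[
\text{(i)}\quad\theta-F\geq K_0\ell/2,\qquad\qquad\text{(ii)}\quad F-f(b)\geq K_0\ell/2\,.
\]
Recall that $K_0=C_3\,q\Lambda K_2$ with $C_3$ large.

In case (i), put $c:=a$. On $B_{T^0}(c,2\Lambda\ell)$ we have $f\geq\theta-2\Lambda\ell$. So all the links of this ball are saturated toward the fine layer.

In case (ii), put $c:=b$. On $B_{T^0}(c,2\Lambda\ell)$ we have $f\leq f(b)+2\Lambda\ell<\theta$. So all the links of this ball are saturated toward the coarse layer.

\emph{A ball whose heights are not too small.} For $v\in V^0$, let $\rad(v)$ be the least radius of a tree ball around $v$ with $x^0$-mass at least $10M$. By (F3) and \eqref{eq:ballmass},
\[
\rad(p(\alpha))\leq4\Lambda\varrho(\alpha)\,.
\]
Start at $v=c$, where $\rad(c)\leq\Lambda\ell$. As long as $B_{T^0}(v,\rad(v))$ contains a vertex $v'$ with $\rad(v')<\rad(v)/2$, move to $v'$. Let $v$ be the final vertex, and put $r:=\rad(v)$ and $U:=B_{T^0}(v,r)$. Then
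\[
U\subseteq B_{T^0}(c,2\Lambda\ell),\qquad x^0(U)\geq10M,\qquad\varrho\geq\frac r{8\Lambda}\ \text{ for all particles in $U$.}
\]
By (F2), $\pi$ maps these particles into $B(v,100r)$. By (F1), that ball has $x^1$-mass at least $R$. So by \eqref{eq:reserve}, some coarse vertex $w$ within distance $O(r)$ of $v$ holds a server.

\emph{The move.} In case (i), move a server from $w$ to the vertex $v^*\in U$ at which $f$ is largest. In case (ii), Lemma~\ref{lem:currents}(b) provides a server at some $v^*\in U$, and we move it to $w$. In both cases the server travels a distance $O(r)$.

To restore feasibility, add to $j$ a unit flow that runs from the destination of the server to its origin. This flow has three parts:
\begin{enumerate}[label=(\arabic*)]
\item tree paths between $v^*$ and the particles of $U$, uniformly over these particles;
\item the links of these particles;
\item the flows of Lemma~\ref{lem:resist} between their images under $\pi$ and $w$.
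\end{enumerate}

Part (2) runs against the direction of saturation, with density $1/x^0(U)\leq1/(10M)\leq\zeta$. It therefore lowers the total link flow by one, and it lowers the cost by at least $K_2r/(8\Lambda)=C_2r/8$.

Parts (1) and (3) have energy $O(r)$, by convexity. Their first-order effect on the cost is the average increase of $f$ along them. For part (3) this is $O(r)$, since $f$ is $K_1$-Lipschitz on $V^1$. For part (1), it is at most zero in case (i), by the choice of $v^*$. It is at most $2r$ in case (ii), by Lemma~\ref{lem:currents}(a).

When $C_2$ is large, the new pair thus satisfies $\cost(j')+\eta\,\W(S,S')\leq\cost(j)$, and it has less total link flow. This contradicts \eqref{eq:equil}, including when $r=0$.
\end{proof}

\begin{lemma}\label{lem:cover}
$S(a)\geq\lfloor z(a)\rfloor$ for every $a\in X$.
\end{lemma}

\begin{proof}
Suppose that $z(a)\geq1$. By (T2) with $\rho=0$, the point $a$ is in $V^0$, and the measure $y$ of the fine layer has $y(a)\geq z(a)$. There are no shipments, so by Lemma~\ref{lem:currents}(a) every tree current is at most $\jb$. Using \eqref{eq:leak} and $(1-\zeta)\kappa\geq\jb$, we get
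\[
S(a)\geq(1-\zeta)\,x^0(a)-\jb\deg a\geq(1-\zeta)\lambda y(a)-2\kappa\geq\Big(1+\frac\e4\Big)z(a)-1-\frac\e{10}>z(a)-1\,.
\]
Since $S(a)$ is an integer, the lemma follows.
\end{proof}

\subsection{Cost of the algorithm}

For layer $i$, define
\[
\Delta^i_t:=\W(x^i_{t-1},x^i_t)+\len(T^i_{t-1}\triangle T^i_t)\,.
\]
We use three properties of the flow chosen at time $t-1$: it makes no shipments, its tree currents are at most one, and it satisfies \eqref{eq:leak}. These also hold at time $0$.

\begin{lemma}\label{lem:forced}
In step 2 of the algorithm, the servers of layer $i$ move a total distance of at most $\frac32\Delta^i_t$.
\end{lemma}

\begin{proof}
The distance in question is $\langle S_{t-1},\phi\rangle$, summed over layer $i$, where $\phi:=d(\cdot,V^i_t)$. The function $\phi$ is $1$-Lipschitz and vanishes on $V_t^i$. Hence $\langle x^i_{t-1},\phi\rangle\leq\W(x^i_{t-1},x^i_t)$.

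Now write $S_{t-1}$ as $x_{t-1}$ minus the net inflow. By \eqref{eq:leak}, the links and the network contribute at most $\frac12\langle x^i_{t-1},\phi\rangle$. A tree edge contributes at most its length, and it contributes nothing if it also belongs to $T^i_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
In view of Lemma~\ref{lem:cover}, it remains to bound the movement. By convex duality, $\Phi_t(S)$ is the maximum of
\begin{equation}\label{eq:dual}
\langle x_t-S,f\rangle-\sum_{uv\in T^0_t\sqcup T^1_t}\frac{(f(u)-f(v))^2}{2\,d(u,v)}-\omega Q_t(f^1)-\zeta\int\big(|f^0(p_t)-f^1(\pi_t)|-K_2\varrho_t\big)_+
\end{equation}
over pairs $f=(f^0,f^1)$ in which $f^i$ is $K_i$-Lipschitz on $V^i_t$. We extend each $f^i$ to $X$ with the same Lipschitz constant.

Let $f$ be optimal for $\Phi_t(\tilde S_t)$. By weak duality, $\Phi_{t-1}(S_{t-1})$ is at least the expression \eqref{eq:dual} for time $t-1$, evaluated at $f$. In that inequality, the term of a tree edge $uv$ is used only as an upper bound on $j\,(f(v)-f(u))-d(u,v)j^2/2$, where $j$ is the old current on the edge. Since $|j|\leq1$, we may use $K_i\,d(u,v)$ instead for each edge that is deleted at time $t$. Edges that are added at time $t$ only decrease \eqref{eq:dual}.

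Subtracting the two expressions and applying Lemma~\ref{lem:forced}, we obtain
\begin{align*}
\Phi_t(\tilde S_t)-\Phi_{t-1}(S_{t-1})\lesssim{}&K_0\Delta^0_t+K_1\Delta^1_t+\omega K_1^2\sup_{f'}|Q_t(f')-Q_{t-1}(f')|\\
&+\zeta\int\big(K_0\,d(p_{t-1},p_t)+K_1\,d(\pi_{t-1},\pi_t)+K_2\,|\varrho_t-\varrho_{t-1}|\big)\,,
\end{align*}
where $f'$ ranges over the $1$-Lipschitz functions.

We now sum over $t$. Property (T4) for the fine layer gives $\|p\|\leq\sum_t\Delta^0_t\lesssim L\|z\|$. Since $R\leq M$, property (T4) for the coarse layer gives
\[
\sum_t\Delta^1_t+\sum_t\int d(\pi_{t-1},\pi_t)\lesssim\|p\|\,.
\]
By (N4), the network terms sum to $O(\omega qD\|p\|)=O(q\|p\|)$, and the height terms sum to $O(K_2\,qD\|p\|)$. Both sums are $O(K_0\|p\|)$, because $D\leq\Lambda$. Therefore
\[
\sum_t\big(\Phi_t(\tilde S_t)-\Phi_{t-1}(S_{t-1})\big)\lesssim K_0L\|z\|\,.
\]

By step 3 of the algorithm, $\eta\,\W(\tilde S_t,S_t)\leq\Phi_t(\tilde S_t)-\Phi_t(S_t)$. The potential starts at zero and is never negative, so step 3 costs $O(K_0L\|z\|/\eta)$ in total. By Lemma~\ref{lem:forced}, step 2 costs $O(L\|z\|)$. Finally, $K_0\lesssim qL^2$ and $L\lesssim q^2\log q/\e$, so
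\[
\|S\|\lesssim\frac{qL^3}\e\,\|z\|\lesssim\frac{q^7(\log q)^3}{\e^4}\,\|z\|\lesssim\frac{(\log h)^8}{\e^4}\,\|z\|\,.\qedhere
\]
\end{proof}

\end{document}
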